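\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}

\newtheorem*{theorem*}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\e{{\varepsilon}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Orb}{\operatorname{Orb}}

\begin{document}
\title{Vanishing center Lyapunov exponents and the density conjecture of Palis}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the $C^1$ density conjecture of Palis in dimension three: every diffeomorphism of a closed 3-manifold is $C^1$-approximated by one which is hyperbolic, or has a homoclinic tangency, or has a heterodimensional cycle. We also prove the conjecture, in every dimension, for partially hyperbolic diffeomorphisms with one-dimensional center. In that class, an open and dense set of diffeomorphisms are either hyperbolic or have a robust heterodimensional cycle.
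\end{abstract}

\section{Introduction}

Let $M$ be a closed Riemannian manifold and $f\in\Diff^1(M)$. An invariant compact set is \emph{partially hyperbolic} if it has a dominated splitting $E^s\oplus E^c\oplus E^u$, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. We call $f$ partially hyperbolic if $M$ is such a set. We call $f$ \emph{hyperbolic} if its chain recurrent set is hyperbolic, which is equivalent to Axiom A with no cycles. A \emph{homoclinic tangency} is a non-transverse intersection of the stable and unstable manifolds of a hyperbolic periodic orbit. A \emph{heterodimensional cycle} is a pair of hyperbolic periodic orbits with different stable dimensions, such that the unstable manifold of each meets the stable manifold of the other.

When the center is one-dimensional, hyperbolicity depends on a single Lyapunov exponent. In their proof of the Ergodic Conjecture on $\mathbb{T}^3$, Gan and Shi \cite{GS} show that joint integrability fixes the center exponent of all periodic orbits. They then obtain hyperbolicity from a criterion of Bonatti, Gan and Yang \cite{BGY}, which needs these exponents to be bounded away from zero. If no such bound is available, there is an evident obstruction to hyperbolicity: a cycle between orbits whose center exponents have opposite signs. That this is the only obstruction, up to perturbation, is a special case of the following conjecture \cite{Pa}.

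\begin{conjecture}[Palis]\label{conj}
Every diffeomorphism is $C^1$-approximated by a hyperbolic diffeomorphism, by one with a homoclinic tangency, or by one with a heterodimensional cycle.
\end{conjecture}

Pujals and Sambarino \cite{PS} proved it on surfaces. In higher dimension, the weak form of the conjecture (Morse--Smale systems or horseshoes) was established by Bonatti, Gan and Wen \cite{BGW} for 3-manifolds and by Crovisier \cite{C1} in general. Wen \cite{We}, Crovisier \cite{C2}, and Crovisier, Sambarino and Yang \cite{CSY} showed that generic dynamics far from these bifurcations is partially hyperbolic. The closest result to the full conjecture is the following.

\begin{theorem*}[\cite{CP}]
Every diffeomorphism is $C^1$-approximated by one with a homoclinic tangency, by one with a heterodimensional cycle, or by one with finitely many hyperbolic attractors whose basins form an open and dense set.
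\end{theorem*}

This leaves two kinds of chain recurrence classes untreated, already in dimension three. They are the homoclinic classes of saddle type with arbitrarily weak center exponents, and the classes without periodic points. We treat both.

\begin{theorem}\label{thm:main}
Conjecture \ref{conj} holds on every closed manifold of dimension three.
\end{theorem}

\begin{theorem}\label{thm:ph}
In any dimension, a partially hyperbolic diffeomorphism with one-dimensional center is $C^1$-approximated by hyperbolic diffeomorphisms or by diffeomorphisms with a heterodimensional cycle.
\end{theorem}

\begin{remark}
We do not prove Conjecture \ref{conj} in dimension four or more. The one case not covered is that of a homoclinic class with two non-uniform center directions, one stable and one unstable. See Proposition \ref{prop:homoclinic} and Lemma \ref{lem:density}.
\end{remark}

Bonatti and D\'iaz \cite{BD} showed that a cycle between orbits whose stable dimensions differ by one can be perturbed into a $C^1$-robust cycle between hyperbolic sets. Theorem \ref{thm:ph} therefore has the following consequence. It may be compared with the recent work of Crovisier and Potrie \cite{CPo} on robust transitivity and trapping regions.

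\begin{corollary}
Among partially hyperbolic diffeomorphisms with one-dimensional center, those which are hyperbolic or have a robust heterodimensional cycle form a $C^1$-open and dense set.
\end{corollary}

For homoclinic classes we start from \cite{CP}: a non-hyperbolic class contains two points on one strong stable leaf. To create a cycle, one has to bring two orbits of an unstable manifold onto one leaf. The difficulty is that a perturbation which steers one of them also moves the other. We overcome it by a selection argument, in the spirit of Pugh's proof of the closing lemma, which uses the order along the center.

Near the classes without periodic points we make the dynamics hyperbolic directly. At widely spaced times, we round the center coordinate to a fine family of plates. Attractors and repellers were created by center perturbations, with other methods, by Bonatti and Guelman \cite{BG} for Anosov flows and by Shi \cite{Sh} on Heisenberg nilmanifolds.

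\vskip 0.5\baselineskip
\noindent{\bf Organization of this paper:} Section \ref{sec:prelim} states the results that we quote. Section \ref{sec:strong} deals with homoclinic classes, and Section \ref{sec:aperiodic} with sets without periodic points. These two sections are independent. They are combined in Section \ref{sec:density}.

\section{Chain recurrence classes and perturbation lemmas}\label{sec:prelim}

Let $\mathcal U\subset\Diff^1(M)$ be the open set of diffeomorphisms which are not approximated by tangencies or by heterodimensional cycles. We always take $C^1$-neighborhoods defined by pointwise bounds, so that perturbations with disjoint supports can be combined.

An invariant bundle $E$ over an invariant compact set is \emph{thin trapped} if there are continuous families of $C^1$ discs $W_w$ of arbitrarily small diameter, with $W_w$ tangent to $E(w)$ at its interior point $w$, such that $f(\overline{W_w})$ lies in the interior of $W_{f(w)}$. These discs are called plaques.

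\begin{theorem}[\cite{BC1,BC2,C2,CP}]\label{thm:generic}
There is a residual set $\mathcal G\subset\mathcal U$, invariant under $f\mapsto f^{-1}$, such that every $f\in\mathcal G$ has the following properties.
\begin{enumerate}
\item All periodic orbits are hyperbolic. Each chain recurrence class is a homoclinic class or is aperiodic, that is, has no periodic point. Periodic orbits in the same class are homoclinically related.
\item Each aperiodic class is partially hyperbolic with $\dim E^c=1$, and all its invariant measures have zero center exponent.
\item Each homoclinic class $H$ has a dominated splitting $E^{cs}\oplus E^{cu}$ extending the hyperbolic splitting of its periodic orbits, and $E^{cs}$ is thin trapped.
\item If $E^{cs}$ is not uniformly contracted, it has a dominated splitting $E^s\oplus E^c$ with $E^s$ uniformly contracted and $\dim E^c=1$. Moreover, $H$ contains periodic orbits whose exponent along $E^c$ is arbitrarily close to zero.
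\item In the situation of item 4, $H$ contains two distinct points on the same strong stable manifold. In particular $E^s\neq\{0\}$.
\end{enumerate}
\end{theorem}

Items 1--4 come from \cite{BC1,C2}; see also \cite[Section 2]{CP}. Item 5 combines two results. Without such a pair of points, $H$ lies in a locally invariant submanifold tangent to $E^c\oplus E^{cu}$ \cite{BC2}. The theorem of \cite{CP} on extremal bundles then shows that $H$ is hyperbolic, since $f$ is far from cycles.

We use Hayashi's connecting lemma in the form given by perturbation boxes \cite[Th\'eor\`eme 2.1]{BC1}.

\begin{theorem}[\cite{Ha,BC1}]\label{thm:connect}
For every neighborhood $\mathcal V$ of $f$ there are $N\ge1$ and $\rho>1$ with the following property. Let $B=B(a,\delta)$ be a small ball disjoint from its first $N$ iterates, and put $\widehat B=\bigcup_{0\le i<N}f^i(B)$. Let $a^*\in B(a,\delta/\rho)$, and let $w\notin\widehat B$ be a negative iterate of $a$. Then there are $g\in\mathcal V$, equal to $f$ outside $\widehat B$, and a segment of $g$-orbit from $w$ to $f^N(a^*)$. Each point of this segment, except the last, lies in $\widehat B$ or is a negative $f$-iterate of $a$.
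\end{theorem}

\begin{theorem}[\cite{Go}]\label{thm:franks}
Let $q$ be a periodic point of $f$, and let $(A_t)_{t\in[0,1]}$ be a path of linear cocycles over its orbit, with $A_0=Df$, which stays $\e$-close to $Df$. Assume that each $A_t$ has a strong stable space of dimension $i$ and a strong unstable space of dimension $j$. Then there is a $C^1$-perturbation $g$ of size $O(\e)$, supported in an arbitrarily small neighborhood of $\Orb(q)$, which preserves this orbit and has derivative $A_1$ along it. Outside that neighborhood, the local strong stable and strong unstable manifolds of dimensions $i$ and $j$ are unchanged.
\end{theorem}

\begin{theorem}[{\cite[Theorem 6.1]{Gu}, as stated in \cite{Sz}}]\label{thm:marker}
Let $f$ be a homeomorphism without periodic points of a compact metric space $K$ of dimension at most $k$. For every $n$ there is an open set $Z$ whose closure is disjoint from its first $n-1$ iterates, such that $K=\bigcup_{0\le i<2(k+1)n}f^i(Z)$.
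\end{theorem}

\section{Weak center exponents and strong connections}\label{sec:strong}

In this section we prove the following.

\begin{proposition}\label{prop:homoclinic}
Let $f\in\mathcal G$, and let $H$ be a homoclinic class on which $E^{cu}$ is uniformly expanded. Then $H$ is hyperbolic.
\end{proposition}

Suppose not. Then items 4 and 5 of Theorem \ref{thm:generic} apply, and $T_HM=E^s\oplus E^c\oplus E^u$ with $E^u=E^{cu}$. We will create a heterodimensional cycle inside $\mathcal U$, which is absurd.

Choose adapted norms on the three bundles, and constants $\lambda<1<C_0$, such that at each point of $H$
$$
\|Df|_{E^s}\|<\lambda,\qquad \|Df|_{E^s}\|<\lambda\|Df|_{E^c}\|,\qquad \|Df|_{E^c}\|<C_0\,m(Df|_{E^s}).
$$
Here $m$ denotes the conorm. Fix small neighborhoods $U$ of $H$ and $\mathcal V$ of $f$. On $U$, every $g\in\mathcal V$ preserves a cone field around $E^u$ and expands it by a factor $\mu>1$, and $g^{-1}$ preserves and expands a cone field around $E^s$. Points whose forward orbit stays in $U$ have local strong stable manifolds $W^{ss}_{loc}$ of uniform size. Points whose backward orbit stays in $U$ have local unstable manifolds $W^u_{loc}$ of uniform size. Both depend continuously on the point and on $g$.

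The first lemma is a quantitative version of a known mechanism; compare \cite[Section 2]{CP}.

\begin{lemma}\label{lem:cycle}
Let $\e$ be small, let $g\in\mathcal V$, and let $p$ be a periodic point with center exponent in $(-\e,0)$. Suppose that $\Orb(p)$ has transverse homoclinic points $a\ne b$, with orbits in $U$, such that $a\in W^{ss}_{loc}(b)$. Then a $C^1$-perturbation of $g$ of size $O(\e)$ has a heterodimensional cycle.
\end{lemma}

\begin{proof}
We first make an arbitrarily small perturbation to obtain two distinct homoclinically related periodic orbits, of points $p_1$ and $q$, such that $q$ has center exponent in $(-\e,0)$ and $W^u(p_1)$ meets $W^{ss}(q)$.

Suppose that $a\notin\Orb(b)$. The horseshoe associated with $b$ contains periodic points $q\to b$ which follow the orbit of $b$ once and spend the rest of their period near $\Orb(p)$. Their center exponents tend to that of $p$, and $W^{ss}_{loc}(q)\to W^{ss}_{loc}(b)$. A fixed small ball around $g^{-1}(a)$ misses these orbits, the other points of $\Orb(a)$, and the forward orbits of the points of $W^{ss}_{loc}(q)$ close to $a$. A perturbation in this ball sends $g^{-1}(a)$ into $W^{ss}(q)$, and its size tends to zero as $q\to b$. We take $p_1\in\Orb(p)$.

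Suppose that $a\in\Orb(b)$. Then the strong stable leaf of $b$ in $W^s(\Orb(p))$ is periodic, so $b\in W^{ss}(q)$ for some $q\in\Orb(p)$. Take for $p_1$ a point of another periodic orbit of the horseshoe. By the inclination lemma, there are orbits in $W^u(p_1)$ which follow a fixed heteroclinic orbit to $\Orb(p)$, then follow the past of $b$, and arrive arbitrarily close to $b$. We conclude by a perturbation in a small ball around $g^{-1}(b)$.

In both cases the ball can be chosen to miss the orbits which realize the homoclinic relation. Now multiply the derivative along $E^c$ by $e^{2\e t}$, $t\in[0,1]$, at each point of $\Orb(q)$. By domination, Theorem \ref{thm:franks} applies with $i=\dim E^s$ and $j=\dim E^u$. It lowers the stable dimension of $q$ by one and keeps the two heteroclinic intersections with $\Orb(p_1)$.
\end{proof}

Fix $\e$, and shrink $\mathcal V$, so that the perturbation of Lemma \ref{lem:cycle} stays in $\mathcal U$. Choose a periodic point $p\in H$ with center exponent in $(-\e,0)$. It remains to find $g\in\mathcal V$, equal to $f$ near $\Orb(p)$, which satisfies the hypothesis of that lemma.

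Let $\mathcal H$ be the set of transverse homoclinic points of $\Orb(p)$. It is dense in $H$. Fix trapped plaques $W_w$ tangent to $E^{cs}$, much smaller than an isolating neighborhood of $\Orb(p)$. Then $W_w\subset W^s(\Orb(p))$ for $w\in\mathcal H$. Hence, for nearby points $u,v\in\mathcal H$,
$$
[u,v]:=W^u_{loc}(u)\cap W_v\quad\text{belongs to }\mathcal H.
$$

The \emph{chart at} $w\in H$ is $(x,y,z)\mapsto\exp_w(x+y+ze)$, where $x\in E^u(w)$, $y\in E^s(w)$, and $e$ is a unit vector of $E^c(w)$. We call $z$ the \emph{height}. We will work at a scale $s\le s_0$. The symbols $o(1)$ and $o(s)$ refer to $s_0\to0$, with all other constants fixed. In regions of size $O(s)$, changes of chart and bounded iterates of $f$ are $o(1)$-close in derivative to block diagonal linear maps. Unstable manifolds and plaques have slope $o(1)$ there. In particular, replacing $u$ by $[u,v]$ changes $y$ and $z$ by $o(s)$.

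The next lemma is the main step. It gives two nearly aligned homoclinic points, and room to move one without disturbing the past of the other.

\begin{lemma}\label{lem:select}
Let $\eta\in(0,1/100]$ and $L\ge1$. For every small $\alpha>0$, all $T\ge10$ and $Q\ge1$, and every sufficiently small $s_0$, there are $s\le s_0$, $d\in[\alpha s/(8C_0),\alpha s]$, points $a,b\in\mathcal H$ and an open interval $I$ such that, in the chart at $a$:
\begin{enumerate}
\item $b=(o(s),y_b,z_b)$ with $s/2\le|y_b|\le2s$;
\item the box $\Delta=\{|x|,|y|,|z|<4s\}$ is disjoint from its first $T$ iterates, and is at distance at least $Qs$ from $\Orb(p)$;
\item $I$ has length at most $2d$, contains $[z_b-d/4,z_b+d/4]$, and is at distance at most $5\eta d$ from $0$;
\item no negative iterate of $a$ or of $b$ lies in the slab $S=\{|x|,|y|<Ld,\ z\in I\}$;
\item no negative iterate of $b$ lies in $\{|x|,|y|,|z|<d/8\}$.
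\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0$ be a compact local unstable manifold of $\Orb(p)$ which $f^{-1}$ maps into its interior. The \emph{generation} of $w\in\mathcal H$ is
$$
n(w)=\min\{n\ge0:\ f^{-n}(w)\in W_0\}.
$$
Then $n(f^{-k}w)=\max(n(w)-k,0)$, and $n([u,v])\le n(u)+1$.

Call $(u,v)\in\mathcal H^2$ a \emph{link} if the coordinates of $u$ in the chart at $v$ satisfy $0<|y|\le s_0$ and $|x|,|z|\le\alpha|y|$. Links exist: iterate the two points given by Theorem \ref{thm:generic}(5) forward, and approximate them by points of $\mathcal H$. Choose a link which minimizes $n(u)+n(v)$, and work in its chart. Name its points $a_0,b_0$ so that $n(a_0)\ge n(b_0)$, and put $s=|y(a_0)-y(b_0)|$. Since $f^{10}(W_0)$ is a compact embedded submanifold, tangent to $E^u$ at its points in $\mathcal H$, we have for small $s_0$:
\begin{equation}\label{eq:embedded}
\text{two distinct points of generation}\le10\text{ in our region never differ by a vector with }|x|\le|y|.
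\end{equation}
In particular $n(a_0)>10$.

\smallskip
\emph{Choice of a plaque.} Let $P$ be the finite set formed by $\Orb(p)$ and the periodic points of $H$ of period at most $T$. These points are hyperbolic. So there is $c>0$ with ${\rm dist}(f^kw,w)\ge c\,{\rm dist}(w,P)$ for $w\in H$ and $1\le k\le T$. Hence item 2 holds as soon as ${\rm dist}(a,P)\ge Q_1s$, for a large constant $Q_1$.

There are a constant $Q_2$, independent of $s_0$, and $\zeta\in\mathcal H$ within $Q_2s$ of $b_0$, such that the part of $W_\zeta$ over $|y|,|z|\le2s$ is at distance at least $Q_1s$ from $P$. Indeed, if $b_0$ is far enough from $P$, take $\zeta=b_0$. Otherwise $b_0$ is within $O(Q_1s)$ of some $p'\in P$. The negative iterates of a point of $H\cap W^u(p')\setminus\{p'\}$ approach $p'$ with bounded ratios of distances. One of them is therefore at a distance comparable to a prescribed large multiple of $Q_1s$, and we take $\zeta$ very close to it.

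\smallskip
\emph{Red and blue points.} Choose $J$ with $(1-\eta)^J<1/(8C_0)$, and put
$$
\sigma=\frac{(1-\lambda)s}{10(J+1)},\qquad \delta=\frac{\alpha s}{4C_0}.
$$
Take $\alpha$ so small that $(2L+3)\alpha s\le\sigma$. For $1\le j\le J+1$, define two subsets of $\mathcal H\cap\{|x|\le3Q_2s\}$:
\begin{align*}
\mathcal A_j&=\{w:\ n(w)\le n(a_0)-5,\ \ |y(w)-y(a_0)|+|z(w)-z(a_0)|\le j\sigma\},\\
\mathcal B_j&=\{w:\ n(w)\le n(b_0),\ \ |y(w)-y(b_0)|+|z(w)-z(b_0)|\le j\sigma\}.
\end{align*}
The points of $\mathcal A_j^+=\mathcal A_j\cup\{a_0\}$ are \emph{red}, and those of $\mathcal B_j$ are \emph{blue}.

\begin{claim}\label{clm:gap}
If $u\in\mathcal A_{J+1}$ and $v\in\mathcal B_{J+1}$, then $|z(u)-z(v)|\ge\delta$.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose not, and consider the pair $(f([u,v]),f(v))$. By the choice of $\sigma$, we have $|y(u)-y(v)|\ge s/2$ and $\lambda|y(u)-y(v)|+o(s)<s$. So the new pair satisfies $0<|y|\le s_0$, $|x|=o(s)$, and $|z|/|y|\le2C_0\delta/s+o(1)<\alpha$. It is a link. The sum of its generations is at most $n(a_0)+n(b_0)-2$, which contradicts minimality.
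\end{proof}

We will select two points $u,v$ of different colors, and set $a=[u,\zeta]$ and $b=[v,\zeta]$. Items 1 and 2 then hold. By item 2, a negative iterate of $a$ or $b$ which lies in $\Delta$ is more than $T$ steps in the past. Its generation is therefore at most
\begin{equation}\label{eq:past}
\max(n(u)-5,0)\qquad\text{or}\qquad\max(n(v)-5,0),\quad\text{respectively}.
\end{equation}

\smallskip
\emph{Case 1: some $v\in\mathcal B_{J+1}$ satisfies $|z(v)-z(a_0)|\le\delta/2$.} Take $u=a_0$ and $d=\delta$, and let $I$ be the interval of radius $0.9d$ around the height of $v$. By \eqref{eq:past}, a negative iterate of $a$ or $b$ in $S$ would belong to $\mathcal A_{J+1}$. This contradicts Claim \ref{clm:gap}. So item 4 holds. The box in item 5 is contained in $S$, and item 3 is clear.

\smallskip
\emph{Case 2: there is no such $v$.} Let $\gamma_j$ be the infimum of the differences of height between $\mathcal A_j^+$ and $\mathcal B_j$. Then $\alpha s\ge\gamma_1\ge\dots\ge\gamma_{J+1}\ge\delta/2$. By the choice of $J$, some $j\le J$ has $\gamma_{j+1}\ge(1-\eta)\gamma_j$. Put $d=\gamma_{j+1}$. Choose $u_1\in\mathcal A_j^+$ and $v_1\in\mathcal B_j$ whose heights differ by at most $(1+3\eta)d$.

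Consider the red points with $|y-y(u_1)|\le2Ld$ and $|z-z(u_1)|\le d/4$, together with the blue points satisfying the same inequalities relative to $v_1$. They all lie in $\mathcal A^+_{j+1}\cup\mathcal B_{j+1}$. Among them, let $v$ be one of \emph{least generation}. Let $u$ be the one of $u_1,v_1$ whose color differs from that of $v$, and let $v'$ be the other one. Orient heights so that $z(u)<z(v')$, and put
$$
I=\big(z(u)+4\eta d,\ z(v)+d/2\big).
$$
After translation to the chart at $a$, this interval satisfies item 3.

We have $n(v)\le n(u)$. So by \eqref{eq:past}, a negative iterate $w$ of $a$ or $b$ lying in $S$, or in the box of item 5, has the color of $u$ and belongs to $\mathcal A_{j+1}\cup\mathcal B_{j+1}$. Its height is thus at distance at least $d$ from both $z(v')$ and $z(v)$. This excludes the interval $(z(u)+3\eta d,\ z(v)+d)$ and proves item 4.

Finally, suppose that $w$ is a negative iterate of $b$ in the box of item 5. Then $w$ is one of the points among which $v$ was chosen, so $n(w)\ge n(v)$. By \eqref{eq:past}, this forces $n(w)=n(v)=0$, and so $n(b)\le1$. Then $w$ and $b$ contradict \eqref{eq:embedded}. This proves item 5.
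\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:homoclinic}]
Let $N,\rho$ be given by Theorem \ref{thm:connect}. Increase $\rho$ to account for the comparison between balls and boxes, and put $\eta=1/(100\rho)$. Then choose, in this order, a large integer $N_1$, a large $L$, a small $\alpha$, a large $T$, a large $Q$, and a small $s_0$. Apply Lemma \ref{lem:select}. Write $N'=N+N_1$, and let $C$ denote constants which depend only on $f$ and $N'$.

\smallskip
\emph{Step 1: moving $a$ across the height of $b$.} Choose $a^*=(0,0,z^*)$, with $|z^*|\le6\eta d$, such that $z^*$ lies in $I$ at distance at least $\eta d$ from $\partial I$. Apply Theorem \ref{thm:connect} in a ball contained in the box of item 5, starting from a far negative iterate of $a$. We obtain $g_0\in\mathcal V$ with $f^N(a^*)\in W^u(\Orb(p),g_0)$.

Let $\xi^t$ be the flow of a vertical vector field compactly supported in $S$. We choose it equal to $2d\,\partial_z$ at the points of the $z$-axis whose height lies in $I$ at distance at least $\eta d$ from $\partial I$. We can arrange that its vertical derivative is $O(1/\eta)$ and its horizontal derivative is $O(1/L)$. For $|t|\le1$, put
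$$
g_t=f^{k+1}\circ\xi^{t/N_1}\circ f^{-k}\quad\text{on }f^k(S),\quad N\le k<N',
$$
and $g_t=g_0$ elsewhere. The $C^1$-size of this modification is $O(1/(\eta N_1))+C/L+o(1)$, so $g_t\in\mathcal V$. Moreover, $g_t$ is $Cd$-close to $f$ in the $C^0$ topology, and equals $f$ outside $\bigcup_{0\le k<N'}f^k(\Delta)$.

By items 2 and 4, and the last assertion of Theorem \ref{thm:connect}, the past $g_0$-orbit of $f^N(a^*)$ avoids the sets $f^k(S)$, $N\le k<N'$. By items 1, 2, 4 and 5, the past $f$-orbit of $f^{N'}(b)$ avoids both perturbations. Hence
$$
f^{N'}(\xi^t(a^*))\quad\text{and}\quad f^{N'}(b)\quad\text{belong to }W^u(\Orb(p),g_t).
$$
We restrict $t$ to the interval on which the height of $\xi^t(a^*)$ runs from $z_b-d/5$ to $z_b+d/5$.

\smallskip
\emph{Step 2: a common future.} Write $W_k$ for the plaque at $f^k(b)$. Call a disc of dimension $\dim E^u$ tangent to the unstable cones a $u$-disc. The trapping of the plaques has a margin independent of $s_0$. Hence there is $C_1\le C$ such that the $g_t$-image of any $u$-disc of radius $C_1d$ centered on $W_k$ contains a $u$-disc of radius $C_1d$ centered on $W_{k+1}$.

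The local unstable manifolds, for $g_t$, of the two points found in Step 1 meet $W_{N'}$ within $o(s)$ of these points. In each of them, take the disc of radius $C_1d\mu^{-(T-N')}$ around the intersection point. These discs lie in $f^{N'}(\Delta)$, so their next $T-N'$ iterates are not affected by the perturbation. By nested intersection they contain points $a_t$ and $b_t$ whose forward $g_t$-orbits stay $C_1d$-close to the plaques $W_k$. Because of the expansion, each local unstable manifold contains only one point whose forward orbit stays near that of $f^{N'}(b)$. So $a_t$ and $b_t$ depend continuously on $t$.

These forward orbits eventually stay in a small neighborhood of $\Orb(p)$. By item 2,
$$
{\rm dist}(g_t(w),f(w))\le (C/Q)\,{\rm dist}(w,\Orb(p))
$$
there. Since $Q$ is large and $p$ is hyperbolic, the orbits converge to $\Orb(p)$. Thus $a_t\ne b_t$ are homoclinic points with orbits in $U$. They are transverse, by the cone condition.

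\smallskip
\emph{Step 3: the strong connection.} We pull back by $f^{N'}$ and use the chart at $a$. The points $f^{-N'}(a_t)$ and $f^{-N'}(b_t)$ are within $Cd\mu^{-(T-N')}+o(s)$ of $\xi^t(a^*)$ and $b$, respectively. Inside $\Delta$, the tangent vectors of $f^{-N'}(W^{ss}_{loc}(b_t))$ are images by $Df^{-T}$ of vectors in the strong stable cone. So this manifold is a graph over the $y$-coordinate, with slope $O(\lambda^T)+o(1)$. Let $c_t$ be its point with the same $y$-coordinate as $f^{-N'}(a_t)$.

Recall that $d\ge\alpha s/(8C_0)$ and that $T$ was chosen after $\alpha$ and $N'$. It follows that the continuous function
$$
t\longmapsto z(f^{-N'}a_t)-z(c_t)
$$
differs from $z(\xi^t(a^*))-z_b$ by less than $d/10$. So it vanishes for some $t$. For this $t$, the points $a_t$ and $f^{N'}(c_t)$ are joined by a short curve tangent to the unstable cones, and their forward $g_t$-orbits stay close. Hence they coincide, and $a_t\in W^{ss}_{loc}(b_t)$.

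Lemma \ref{lem:cycle} now gives a heterodimensional cycle in $\mathcal U$. This is a contradiction.
\end{proof}

\section{Vanishing center exponents without periodic points}\label{sec:aperiodic}

In this section $f$ is any $C^1$ diffeomorphism.

\begin{proposition}\label{prop:aperiodic}
Let $K$ be a partially hyperbolic set with $\dim E^c=1$ and without periodic points. Assume that every invariant measure on $K$ has zero center exponent. Then, for every $C^1$-neighborhood $\mathcal V$ of $f$, there is a neighborhood $U$ of $K$ with the following property.

For every invariant compact set $\Lambda\subset U$ and every open set $V\supset\Lambda$, there is a neighborhood $V'$ of $\Lambda$, and there are $g\in\mathcal V$ arbitrarily $C^0$-close to $f$ and equal to $f$ outside $V$, such that every chain transitive set of $g$ contained in $V'$ is hyperbolic.
\end{proposition}

We first construct a map $F=G\circ f$, where $G$ rounds the center coordinate to a family of plates. The map $G$ is not $C^1$-close to the identity, but it is supported on the base of a high tower. Spreading it along the tower gives a diffeomorphism $g\in\mathcal V$ conjugate to $F$. The rounding is steep across certain thresholds. The main point is to place these thresholds away from the images of the plates.

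\medskip
\noindent{\bf Constants.} Put
$$
D=3(\dim M+1)^2+1,\quad P_0=3,\quad P_{r+1}=3+2D(P_r+4),\quad P=P_D,\quad B=3P+8.
$$
Fix a smooth nondecreasing function $\beta:[0,\infty)\to[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Lemma \ref{lem:graph} below provides $m,\sigma\in(0,1)$, depending only on $B$ and $\dim M$. Put
$$
\kappa=\frac{m}{6(P+4)},\qquad m'=\frac m4\Big(\frac\kappa2\Big)^D,\qquad \eta=\frac m{10}.
$$
Choose $\Gamma\ge2$, and then $t\in(0,\kappa]$, such that
\begin{equation}\label{eq:constants}
(\Gamma-1)m'\ge B,\qquad \Gamma(\kappa/4)^D\ge16,\qquad t(\Gamma+1)^D\le1/16.
\end{equation}
Finally, let $n$ be large in terms of these constants, $f$ and $\mathcal V$, and put $\ell=(D-1)n$.

\medskip
\noindent{\bf The tower.} Apply Theorem \ref{thm:marker} with $(\dim M+1)n$ in place of $n$. Cover $\overline Z$ by closed sets $Z_0,\dots,Z_{\dim M}$, each a finite disjoint union of sets so small that $E^c$ is orientable over them. The compact set $\bigcup_if^{in}(Z_i)$ is disjoint from its first $n-1$ iterates, and it meets every segment of orbit of length $\ell$ in $K$. The bundle $E^c$ is orientable over it. Take small open neighborhoods $W_1\Subset W$ of this set in $M$.

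Fix adapted Euclidean norms on $E^s$ and $E^u$. Since all center exponents vanish, averaging gives a norm on $E^c$ for which $|\log\|Df|_{E^c}\||<1/(2\ell)$. We choose $U$ so small that the splitting, this inequality and the orientation over $W$ extend to the maximal invariant set in $\overline U$. We also require that every segment of orbit of length $\ell$ in $U$ meets $W_1$. In short:
\begin{itemize}
\item visits to $W$ are at least $n$ steps apart, so $\ell$ consecutive times contain at most $D$ of them;
\item over at most $\ell$ steps, the center derivative of $f$ has modulus in $(1/2,2)$.
\end{itemize}

Now let $\Lambda$ and $V$ be given. Extend the bundles and norms continuously from $\Lambda$. Let $V'\Subset V_0$ be small neighborhoods of $\Lambda$. Let $\chi:M\to[0,1]$ be smooth, compactly supported in $W\cap V_0$, and equal to $1$ near $\overline{W_1}\cap\overline{V'}$.

\medskip
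\noindent{\bf Charts.} For a large $R$ and a small $\e$, the chart at $q$ is now
$$
(x,y,z)\longmapsto\exp_q\big(\e(Rx+Ry+ze_q)\big),\qquad x\in E^u(q),\quad y\in E^s(q).
$$
Here $e_q$ is a unit center vector, positively oriented if $q\in W$. In this section, $o(1)$ denotes a quantity which can be made arbitrarily small, after $R$ is fixed, by choosing first $V_0$ and then $\e$ small.

On bounded boxes, changes of chart are $o(1)$-close in $C^1$ to affine maps which act isometrically on the three factors. Bounded iterates of $f$ are $o(1)$-close in $C^1$ to block diagonal affine maps. Indeed, the off-diagonal terms are $o(1)$ before rescaling, and rescaling multiplies them by at most $R$. The function $\chi$ is $o(1)$-close in $C^1$ to a constant on such boxes. We also fix a smooth vector field $X$ on $W\cap V_0$ which is $o(1)$-close to $q\mapsto e_q$.

Choose a maximal family of points $p_j\in W\cap V_0$ whose boxes $\{|x|,|y|,|z|<1/4\}$ are disjoint. The boxes of size $2/3$ then cover $W\cap V_0$. A box of given size contains a bounded number of the $p_j$, independently of $R$ and $\e$. Given numbers $h_j\in[0,1]$, define the thickened plates
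$$
\mathcal O=\bigcup_j\mathcal O_j,\qquad
\mathcal O_j=\big\{|x|,|y|<3,\ \ |z-h_j+B\beta(|x|)|<m\big\}\quad\text{in the chart at }p_j.
$$

\begin{lemma}\label{lem:graph}
There are $m,\sigma>0$, depending only on $B$ and $\dim M$, such that for every $L$, once the errors $o(1)$ are small enough, the $h_j$ can be chosen with the following property. Let $q\in\supp\chi$, and let $\tau_0:E^s(q)\to[-2B,2B]$ be $C^1$ and $\sigma$-Lipschitz. Then there is a $C^1$, $1$-Lipschitz function $\tau$ with $|\tau-\tau_0|\le1$ such that, in the chart at $q$,
$$
|z-\tau(y)|\ge m\quad\text{for all }(x,y,z)\in\overline{\mathcal O}\text{ with }|x|\le\sigma,\ \ |y|,|z|\le L.
$$
\end{lemma}

\begin{proof}
Let $u=\dim E^u$ and $L_0=10(u+2)$. If $p_j$ has coordinates $(x_j,y_j,z_j)$ in the chart at $q$, put $H_j(q)=z_j+h_j-B\beta(|x_j|)$. Up to $o(1)$, this is the height of the plate $j$ over $x=0$.

\begin{claim}
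For some $\eta_0\in(0,1/2)$, depending only on $B$ and $\dim M$, the $h_j$ can be chosen so that for each $q\in W\cap V_0$ at most $u+1$ indices satisfy $|x_j|\le4$, $|y_j|\le L_0$ and $|H_j(q)|\le\eta_0$.
\end{claim}

\begin{proof}[Proof of the claim]
Choose the $h_j$ independently and uniformly in $[0,1]$. Suppose that a set $J$ of $u+2$ indices satisfies the inequalities for some $q$. Then the $p_j$, $j\in J$, lie in a box of bounded size. Write $(x'_j,y'_j,z'_j)$ for their coordinates in the chart at one of them. There is $(x,z)$, in a fixed bounded subset of $\mathbb R^{u+1}$, such that
$$
\big|z'_j-z+h_j-B\beta(|x'_j-x|)\big|\le2\eta_0\qquad\text{for all }j\in J.
$$
Call this event $E_J$. It puts $(h_j)_{j\in J}\in\mathbb R^{u+2}$ within $O(\eta_0)$ of a Lipschitz image of a bounded subset of $\mathbb R^{u+1}$. So $E_J$ has probability $O(\eta_0)$. It depends only on $(h_j)_{j\in J}$, and each index belongs to boundedly many of the sets $J$ that can occur. For small $\eta_0$, the Lov\'asz local lemma \cite{EL} gives a choice for which no $E_J$ holds.
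\end{proof}

Put $r=\eta_0/(10(u+1))$ and $m=r/4$, and let $\sigma$ be small. Among the indices with $|x_j|\le7/2$, $|y_j|\le L+4$ and $|z_j|\le4B$, call $j$ \emph{close} if $|H_j(q)-\tau_0(y_j)|\le\eta_0/2$. Join two close indices if $|y_j-y_{j'}|\le10$.

Each connected component $\mathcal C$ of this graph has at most $u+1$ elements. Otherwise $u+2$ close indices would lie within $L_0-1$ of some $y_*$, and would contradict the claim at the point $(0,y_*,\tau_0(y_*))$. So we can choose $e_{\mathcal C}\in[0,\eta_0/4]$ at distance at least $r$ from all the numbers $H_j(q)-\tau_0(y_j)$, $j\in\mathcal C$.

Let $\varphi_{\mathcal C}$ be a smooth $2$-Lipschitz function with values in $[0,1]$, equal to $1$ on $\bigcup_{j\in\mathcal C}B(y_j,4)$ and supported in $\bigcup_{j\in\mathcal C}B(y_j,5)$. These supports are disjoint. Put
$$
\tau=\tau_0+\sum_{\mathcal C}e_{\mathcal C}\varphi_{\mathcal C}.
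$$
Let $(x,y,z)\in\overline{\mathcal O_j}$ be as in the statement. We may assume $|z|\le2B+2$, so that $j$ is one of the indices considered. Then $|y-y_j|<4$ and $|z-H_j(q)|\le m+O(B\sigma)+o(1)$. Whether or not $j$ is close, we have $|H_j(q)-\tau(y)|\ge r-4\sigma$. This gives $|z-\tau(y)|\ge m$.
\end{proof}

\noindent{\bf Rounding.} Let $V_j=\{|x|,|y|<3,\ |z|<2B\}$ in the chart at $p_j$. Suppose that we have $C^1$ functions $\tau_j(x,y)$, called \emph{thresholds}, with
$$
|\tau_j-B\beta(|y|)|\le P.
$$
We call a bound for the left-hand side a \emph{precision} of $\tau_j$. We also assume that their derivatives are bounded independently of $R$, $V_0$ and $\e$.

Let $\omega$ be a smooth concave function with $\omega=0$ on $[0,\infty)$ and $\omega'=\Gamma$ on $(-\infty,-\eta/\Gamma]$. Then $\omega(\theta)\le\min(0,\Gamma\theta+\eta)$, and in particular $\omega(\theta)\le\theta+1$. On $V_j$ put
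$$
a_j=h_j-B\beta(|x|)-z+\omega\big(z-\tau_j(x,y)\big).
$$
Near $\supp\chi$, let $a(p)$ be the regularized maximum, with parameter $\eta$, of the numbers $a_j(p)$ with $p\in V_j$ \cite[Lemma I.5.18]{De}. Thus $\max a_j\le a\le\max a_j+\eta$. Moreover, $a$ depends only on the \emph{active} $a_j$, those within $2\eta$ of the maximum. Its derivative is a convex combination $\sum w_j\,da_j$ of their derivatives.

Suppose that all the thresholds with $p\in V_j$ have precision $P'\le P$. Then
\begin{equation}\label{eq:bound}
|a(p)|\le P'+4.
\end{equation}
For the lower bound, take $j$ whose box of size $2/3$ contains the point $P'+2$ units below $p$. In that chart $p$ has $|x|,|y|<1$ and $P'+1<z<P'+3$, so $a_j(p)\ge-P'-3$. The upper bound follows from
$$
a_j\le2+P'-B\beta(|x|)-B\beta(|y|).
$$
In particular, an active $a_j$ is at least $-P-5$. The last inequality shows that $a_j$ is inactive if $|x|\ge2$ or $|y|\ge2$. It is also inactive if $z\ge B$, since $a_j\le1-z$, and if $z\le-B$, since then $a_j\le2+z+2P$. Hence $a$ is $C^1$. Define
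$$
G_k(p)=\exp_p\Big(\frac kn\,\e(1-t)\chi(p)a(p)X(p)\Big),\quad 0\le k\le n,\qquad G=G_n,\qquad F=G\circ f.
$$
In charts, $G$ is $o(1)$-close in $C^1$ to $(x,y,z)\mapsto(x,y,z+(1-t)\chi a)$. Its vertical derivative is
\begin{equation}\label{eq:vertical}
G'=1-(1-t)\chi+(1-t)\chi\,\Theta+o(1),\qquad \Theta:=\sum w_j\,\omega'(z-\tau_j)\in[0,\Gamma].
\end{equation}
So $t/2\le G'\le\Gamma+1$. The maps $G_k$ are local diffeomorphisms homotopic to the identity, hence diffeomorphisms. They preserve $W$.

\begin{lemma}\label{lem:round}
Let $p$ satisfy $\chi(p)\ge1-2\kappa$.
\begin{enumerate}
\item If $\Theta(p)<\Gamma$, then $G(p)\in\mathcal O$.
\item If $|z-\tau_j|\ge m'$ at $p$ for every $j$ with $p\in V_j$, then $\Theta(p)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\Theta(p)<\Gamma$, some active $j$ has $z-\tau_j>-\eta/\Gamma$, and so $|\omega(z-\tau_j)|\le\eta$. In the chart at $p_j$, the height of $G(p)$ then differs from $h_j-B\beta(|x|)$ by at most
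$$
4\eta+(2\kappa+t)(P+4)+o(1)<m.
$$
This proves item 1. If $z-\tau_j\le-m'$, then $a_j\le2+P-(\Gamma-1)m'<-P-5$ by \eqref{eq:constants}, so $j$ is inactive. If $z-\tau_j\ge m'$, then $\omega'(z-\tau_j)=0$. This proves item 2.
\end{proof}

\noindent{\bf Choice of the thresholds.} Call $j$ \emph{regular} if $V_j$ meets $\supp\chi$ and $\chi(f^{-k}p_j)=1$ for some $1\le k\le\ell$. If $j$ is not regular, put $\tau_j=B\beta(|y|)$. If $j$ is regular, let $k_j$ be the least $k\ge1$ with $\chi(f^{-k}p_j)\ge1-\kappa$. Then $n\le k_j\le\ell$. Put $q_j=f^{-k_j}(p_j)$ and $\Phi_j=f\circ F^{k_j-1}$.

\begin{lemma}\label{lem:threshold}
The thresholds can be chosen with precision $P$, and with derivatives bounded independently of $R$, $V_0$ and $\e$, so that for every regular $j$ and every $p\in V_j$,
$$
\Phi_j^{-1}(p)\in\overline{\mathcal O}\quad\Longrightarrow\quad|z-\tau_j|\ge m'\ \text{ at }p.
$$
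\end{lemma}

\begin{proof}
In the charts at $q_j$ and $p_j$, the map $f^{k_j}$ is $o(1)$-close to $(A^ux,A^sy,cz)$, with $1/2<|c|<2$. Since $k_j\ge n$ is large, the function $\tau_0(y)=B\beta(|A^sy|)/c$ is $\sigma$-Lipschitz, and $|A^ux|\le4$ implies $|x|\le\sigma$. Fix $L$, depending on $n$ and the earlier constants, such that $|A^sy|\le4$ implies $|y|\le L$, and such that $L\ge4B+2D(P+4)+1$. Let $\tau$ be given by Lemma \ref{lem:graph}. We want the graph of $\tau_j$ to be the image of $\{z=\tau(y)\}$ under $\Phi_j$.

The map $\Phi_j$ involves other thresholds, so we must check that this definition is not circular. Say that a regular $j$ \emph{depends on} $j'$ if $V_{j'}$ meets $\supp\chi$ and $p_{j'}$ lies in the box of size $L_1$ around $f^{-i}(p_j)$, for some $0<i<k_j$. Here $L_1$ is a constant, independent of $R$ and $\e$. It is chosen so large that $\Phi_j$, on the box of size $L$ around $q_j$, involves only such indices $j'$.

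A chain of dependencies starting at $j$ follows the backward orbit of $p_j$ with error $o(1)$, and each step takes at least $n$ iterates. Along the part of the orbit which it covers, $\chi\le1-\kappa+o(1)$. So the chain cannot reach the time $k\le\ell$ at which $\chi(f^{-k}p_j)=1$. It therefore has fewer than $D$ steps. Define the \emph{rank} of $j$ as the length of the longest chain starting at $j$, and construct the thresholds by induction on the rank.

Suppose that the thresholds of rank at most $r$ have precision $P_r$, and let $j$ have rank $r+1$. By \eqref{eq:bound}, $\Phi_j$ differs from $f^{k_j}$, up to $o(1)$, by at most $D$ vertical displacements, each of size at most $P_r+4$. Each is then multiplied by a factor of modulus less than $2$. By \eqref{eq:vertical}, the image of the graph of $\tau$ is a graph over $\{|x|,|y|<3\}$. Its precision is $3+2D(P_r+4)=P_{r+1}$. Its slope is bounded in terms of $n$, the earlier constants, and the slopes of lower rank. For rank zero there is no displacement, and the precision is $P_0$.

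Finally, let $p\in V_j$ with $\Phi_j^{-1}(p)\in\overline{\mathcal O}$. This point satisfies $|x|\le\sigma$ and $|y|,|z|\le L$, so its vertical distance to the graph of $\tau$ is at least $m$. At all intermediate times $\chi\le1-\kappa+o(1)$, and so $G'\ge\kappa/2$. The vertical distance from $p$ to the graph of $\tau_j$ is thus at least $\frac m2(\kappa/2)^D-o(1)\ge m'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aperiodic}]
\emph{Spreading the perturbation.} Define two diffeomorphisms, equal to the identity outside $\bigcup_{0\le k<n}f^k(W)$, by
$$
\Xi=f^kG_{k+1}G_k^{-1}f^{-k},\qquad \Psi=f^kG_{k+1}G^{-1}f^{-k}\qquad\text{on }f^k(W),\quad0\le k<n.
$$
Put $g=\Xi\circ f$. A direct check on each floor of the tower gives $g\circ\Psi=\Psi\circ F$.

In charts, $\Xi$ changes only $z$, up to $o(1)$ in $C^1$. Its vertical derivative is $1+O(\Gamma/(tn))$. The derivative of its $z$-component in $(x,y)$ is bounded independently of $R$. In the metric of $M$, this last term is divided by $R$. So $g\in\mathcal V$ if we choose $n$ large, then $R$ large, and then $V_0$ and $\e$ small. For small $V_0$, we have $g=f$ outside $V$. Also $g\to f$ and $\Psi\to{\rm Id}$ in the $C^0$ topology as $\e\to0$.

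After slightly shrinking $V'$ in the statement, it suffices to consider a chain transitive set $Y\subset V'$ of $F$. The set $\Psi(Y)$ is partially hyperbolic for $g$. In charts, $Dg$ is block triangular with dominated diagonal blocks, up to $o(1)$. Its center bundle is therefore $o(1)$-close to the vertical, and the same holds for $F$ on $Y$. So the center derivative of $F$ is the product of the vertical derivatives, up to a factor $1+o(1)$ at each step.

\smallskip
\emph{The trap.} Put $\mathcal T=\mathcal O\cap\{\chi>1-\kappa/2\}$. Over $\ell$ steps, $F$-orbits are $o(1)$-close to $f$-orbits. So every segment of orbit of length $\ell$ in $Y$ meets the interior of $\{\chi=1\}$.

\begin{claim}\label{clm:trap}
Let $w_0\in Y\cap\overline{\mathcal T}$ and $w_i=F^i(w_0)$. Let $i>0$, and suppose that $p=f(w_{i-1})$ satisfies $\chi(p)\ge1-2\kappa$. Then $\Theta(p)=0$ and $w_i\in\mathcal O$.
\end{claim}

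\begin{proof}[Proof of the claim]
We use induction on $i$. Let $p\in V_j$. The backward $f$-orbit of $p_j$ follows $w_{i-1},w_{i-2},\dots$ for $\ell$ steps with error $o(1)$. Hence $j$ is regular. Since $\chi(w_0)\ge1-\kappa/2$, we have $k_j\le i$. The point $\Phi_j^{-1}(p)=w_{i-k_j}$ satisfies $\chi\ge1-\kappa-o(1)$. It lies in $\overline{\mathcal O}$, by hypothesis if $k_j=i$ and by induction otherwise. Lemma \ref{lem:threshold} gives $|z-\tau_j|\ge m'$ at $p$. This holds for every such $j$, so Lemma \ref{lem:round} applies.
\end{proof}

Suppose that $Y$ meets $\mathcal T$. The set $A=Y\cap\bigcup_{0\le i<\ell}F^i(\mathcal T)$ is nonempty and open in $Y$. By the claim, $F(A)\subset A$ and $F^\ell(\overline A)\subset A$. Since $Y$ is chain transitive, $A=Y$. So in any $\ell$ steps there is a visit with $\chi=1$ and $\Theta=0$, at which $G'\le2t$. By \eqref{eq:constants}, the product of the vertical derivatives over these steps is at most
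$$
2\cdot2t\,(\Gamma+1)^D\le1/4.
$$
The center is uniformly contracted on $Y$.

Suppose that $Y$ misses $\mathcal T$. By Lemma \ref{lem:round}(1), $\Theta=\Gamma$ at every visit with $\chi>1-\kappa/3$, and there $G'\ge\Gamma/2$. At the other visits $G'\ge\kappa/4$. The product over $\ell$ steps is at least
$$
\tfrac12\cdot\tfrac\Gamma2\,(\kappa/4)^D\ge4.
$$
The center is uniformly expanded on $Y$.

In both cases $Y$ is hyperbolic, and so is $\Psi(Y)$.
\end{proof}

\section{Density of hyperbolicity}\label{sec:density}

The next lemma holds in every dimension.

\begin{lemma}\label{lem:density}
Let $f\in\mathcal G$. If all homoclinic classes of $f$ are hyperbolic, then $f$ is a $C^1$-limit of hyperbolic diffeomorphisms.
\end{lemma}

\begin{proof}
Let $\mathcal R(f)$ be the chain recurrent set. A hyperbolic chain recurrence class is open in $\mathcal R(f)$, so the union $K$ of the aperiodic classes is compact. By Conley theory, the space of classes is compact and totally disconnected.

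The splitting of an aperiodic class extends to all nearby classes. We can therefore partition $K$ into finitely many compact unions of classes $K_1,\dots,K_r$, each partially hyperbolic with one-dimensional center. Every ergodic measure on $K_i$ has a zero exponent by Theorem \ref{thm:generic}(2), and this can only be the center exponent.

Given a neighborhood $\mathcal V$ of $f$, let $U_i$ be the neighborhood of $K_i$ provided by Proposition \ref{prop:aperiodic}. Choose disjoint unions of classes $\Lambda_i$, open and closed in $\mathcal R(f)$, with $K_i\subset\Lambda_i\subset U_i$. The remainder $\Lambda_0=\mathcal R(f)\setminus\bigcup_{i\ge1}\Lambda_i$ is a finite union of hyperbolic classes.

Choose small neighborhoods $N_0,\dots,N_r$ of $\Lambda_0,\dots,\Lambda_r$ with $\overline{N_i}\cap\big(\overline{N_j}\cup f(\overline{N_j})\big)=\emptyset$ for $i\neq j$. We may assume that the maximal invariant set in $\overline{N_0}$ is hyperbolic. For each $i\ge1$, apply Proposition \ref{prop:aperiodic} with $\Lambda=\Lambda_i$ and $V=N_i$. It gives a neighborhood $N_i'\subset N_i$ of $\Lambda_i$ and perturbations supported in $N_i$. Combining them, we obtain $g\in\mathcal V$, equal to $f$ on $N_0$ and arbitrarily $C^0$-close to $f$.

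The chain recurrent set varies upper semicontinuously in the $C^0$ topology. So each chain recurrence class of $g$ lies in $N_0$ or in one of the $N_i'$, and is hyperbolic. By compactness, $\mathcal R(g)$ is hyperbolic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\mathcal G$ is dense in $\mathcal U$, it suffices to approximate each $f\in\mathcal G$ by hyperbolic diffeomorphisms. Let $H$ be a homoclinic class of $f$. If $E^{cs}$ is not uniformly contracted, then $\dim E^{cs}\ge2$ by items 4 and 5 of Theorem \ref{thm:generic}. Applying the same to $f^{-1}$, if $E^{cu}$ is not uniformly expanded, then $\dim E^{cu}\ge2$. In dimension three these cannot both occur. So Proposition \ref{prop:homoclinic}, applied to $f$ or to $f^{-1}$, shows that $H$ is hyperbolic. We conclude by Lemma \ref{lem:density}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ph}]
Partial hyperbolicity with one-dimensional center is an open condition, and it excludes homoclinic tangencies. So a diffeomorphism of this type which is not approximated by heterodimensional cycles belongs to $\mathcal U$. It is then a limit of diffeomorphisms $f\in\mathcal G$ of the same type. On each homoclinic class of such an $f$, either $E^{cs}$ is the global bundle $E^s$, or $E^{cu}$ is the global bundle $E^u$. Proposition \ref{prop:homoclinic} and Lemma \ref{lem:density} finish the proof.
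\end{proof}

\end{document}
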